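\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\card}{card}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}
\newtheorem*{theoremA*}{Theorem A}
\newtheorem*{conjL*}{Conjecture L}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Packing dimension and singular vectors on Veronese curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The singular vectors of $\R^n$ meet almost every translate of the Veronese curve
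$(\xi,\ldots,\xi^n)$ in a set of packing dimension at most $1/(n+1)$. We prove that the
curve itself is an exception for every $n\ge3$. The packing dimension of its singular
points is at least $2/(n+1)$, it is $\gg1/\log n$, and it is at least $1/2$ when $3$
divides $n$. Assuming the algebraic independence of logarithms of algebraic numbers, we
show that it tends to $1$ along a set of degrees of density one. The Hausdorff dimension,
asked for by Bugeaud, Cheung and Chevallier, is not determined here.
\end{abstract}

\section{Introduction and results}

\subsection{Overview of known results}

We write $\Vert\theta\Vert$ for the distance from $\theta\in\R^n$ to $\Z^n$, and $\dim_P$
for the packing dimension.

\begin{definition}
A vector $\theta$ in $\R^n$ is singular if
$\min_{1\le q\le T}\Vert q\theta\Vert=o(T^{-1/n})$ as $T\to\infty$, where $q$ runs over the
integers. We denote by $\cS_n$ the set of transcendental real numbers $\xi$ for which
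$(\xi,\xi^2,\ldots,\xi^n)$ is singular.
\end{definition}

The size of the set of all singular vectors is known. Its Hausdorff dimension was found by
Cheung \cite{Ch} and by Cheung and Chevallier \cite{CC}, and its packing dimension by Das,
Fishman, Simmons and Urba\'nski \cite{DFSU}.

\begin{theoremA*}
For $n\ge2$, the singular vectors of $\R^n$ form a set of Hausdorff and packing dimension
$n^2/(n+1)$.
\end{theoremA*}

Curves are harder to handle. Khintchine's construction of singular vectors extends to
analytic manifolds of dimension at least two \cite{KMW}, but it needs hyperplane sections
of positive dimension. The set $\cS_n$ has Lebesgue measure zero; see Shah \cite{Sh} for a
stronger statement. Roy \cite{Roy} discovered that $\cS_2$ is nonempty, Bugeaud and Laurent
\cite{BL} gave uncountably many of its elements, and Moshchevitin \cite{Mo} recently found
totally irrational singular vectors on the graphs of rational polynomials of degree at
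least three. Bugeaud, Cheung and Chevallier \cite[Problem 4]{BCC} ask for the Hausdorff
dimension of $\cS_n$. Their motivation is that $\cS_n$ contains all the counterexamples to
Wirsing's conjecture in degree $n$. They also raise questions about the packing dimension
of sets of singular vectors.

Theorem A suggests a value for both dimensions. A set of packing dimension $d\ge n-1$ in
$\R^n$ meets almost every line of a given direction in a set of packing dimension at most
$d-n+1$. Straightening the curves by a diffeomorphism, we get
\begin{equation}\label{eq:generic}
\dim_P\{\xi:(\xi,\xi^2+c_2,\ldots,\xi^n+c_n)\text{ is singular}\}\le\frac1{n+1}
\end{equation}
for almost all $(c_2,\ldots,c_n)$.

\subsection{New results}

We show that \eqref{eq:generic} fails for the Veronese curve itself, and by a wide margin.

\begin{theorem}\label{thm:one}
Let $3\le k\le n$ be integers such that $k$ divides neither $n+1$ nor $n+2$. Then
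\[
\dim_P\cS_n\ge\frac2{k+1}.
\]
\end{theorem}

\begin{corollary}\label{cor:one}
There is an absolute constant $c>0$ such that, for all $n\ge3$,
\[
\dim_P\cS_n\ge\max\Bigl\{\frac2{n+1},\frac c{\log n}\Bigr\}.
\]
If $3$ divides $n$, then $\dim_P\cS_n\ge1/2$.
\end{corollary}

The second theorem depends on a well-known special case of Schanuel's conjecture.

\begin{conjL*}
The logarithms of multiplicatively independent positive real algebraic numbers are
algebraically independent over $\Q$.
\end{conjL*}

\begin{theorem}\label{thm:two}
Assume Conjecture L. Let $2\le a<b\le n$ be integers such that no integer in $(a,b]$
divides $n+1$ or $n+2$. Then
\[
\dim_P\cS_n\ge1-\frac ab.
\]
\end{theorem}

\begin{corollary}\label{cor:two}
Assume Conjecture L. Then $\dim_P\cS_n\ge\frac12-\frac1n$ for all $n\ge3$, and for each
$\eps>0$ the integers $n$ with $\dim_P\cS_n<1-\eps$ have density zero.
\end{corollary}

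\begin{remark}
These results fall short of the problem in \cite{BCC}. They are lower bounds, they concern
the packing dimension only, and Theorem \ref{thm:two} is conditional. Conjecture L is used
only through Lemma \ref{lem:units}, which needs a certain line to be dense in the unit
torus of a totally real field.
\end{remark}

\subsection*{Sketch of the proofs}

A number $\xi$ is singular when, at every large height $T$, some integer polynomial of
degree at most $n$ takes a value $o(T^{-n})$ at $\xi$. Near a root $\alpha$ of an
irreducible polynomial $P$ of degree $k$, multiples of powers of $P$ do this until $T$ is
about $|\xi-\alpha|^{-1/k}$. By Liouville's inequality, this is also the first height at
which a polynomial $S$ coprime to $P$ can vanish at $\xi$. Whether $S$ can take over from
$P$ is therefore a matter of constants. We gain an arbitrarily large constant by keeping
the resultant of $P$ and $S$ fixed while the heights grow. This is done by multiplying by
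units of $\Q(\alpha)$.

When the degree goes up from $a$ to $b$, we may add multiples of $P$ to $S$. This gives
about $T^{b+1-a}$ roots spaced about $T^{-b-1}$ apart, and the dimension comes from these
roots. To repeat the step we must lead each of them back to degree $a$. One degree can be
lost unconditionally, which gives Theorem \ref{thm:one}. To lose more, we insert a step of
Euclid's algorithm between two descents. The resultant then becomes large, and we use a
simultaneous approximation given by a sum of residues.

Several ingredients are classical. The nested construction follows Khintchine's scheme, as
in \cite{KMW}. Units were used to approximate algebraic numbers by Peck \cite{Pe}.
Resultants of consecutive approximations are the main tool for the upper bounds on uniform
exponents in \cite{DS,BS}. Lemma \ref{lem:integral} is a form of the duality between the
ideals attached to a binary form; see \cite{Wo}. Schanuel's conjecture is a usual way to
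rule out relations between logarithms of units; see for instance \cite{PR}.

\subsection{Questions and problems}

\begin{problem}
Is $\dim_P\cS_n$ equal to $(n-1)/(n+1)$ for every $n\ge2$? In particular, is
$\dim_P\cS_3=1/2$?
\end{problem}

This value would be a lower bound if one could always descend from degree $n$ to degree
$2$.

\begin{problem}
Can Conjecture L be removed from Theorem \ref{thm:two}?
\end{problem}

\section{Definitions and results about singular points}

Fix $n\ge3$. We write $\Z[X]_m$ and $\R[X]_m$ for the polynomials of degree at most $m$.
The height $H(F)$ of a polynomial is the largest absolute value of its coefficients, and
$H(\alpha)$ is the height of the minimal polynomial of $\alpha$ over $\Z$. In bounded
degree we have $H(FG)\asymp H(F)H(G)$. Irreducible means irreducible over $\Q$. The letter
$C$ denotes large constants which depend only on $n$.

For $\xi\in(0,1)$ and $T\ge1$, set
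\begin{gather*}
\psi(\xi,T)=T^n\min\{|F(\xi)|:F\in\Z[X]_n,\ 0<H(F)\le T\},\\
\Psi(\xi,T_0)=\sup_{T\ge T_0}\psi(\xi,T).
\end{gather*}
By Khintchine's transference theorem \cite[Chapter V]{Cas}, the vector $(\xi,\ldots,\xi^n)$
is singular if and only if $\psi(\xi,T)\to0$ as $T\to\infty$. Clearly
\begin{equation}\label{eq:lip}
|\psi(\xi,T)-\psi(\xi',T)|\le n^2T^{n+1}|\xi-\xi'|,
\end{equation}
which gives the next lemma.

\begin{lemma}\label{lem:trans}
Suppose that $\Psi(\gamma,T_0)<\eps$, and let $T_1\ge1$. If $\beta$ is close enough to
$\gamma$ and $\Psi(\beta,T_1)<\eps$, then $\Psi(\beta,T_0)<\eps$.
\end{lemma}

\begin{definition}
A sequence $(\gamma_\mu)$ is \emph{$\eps$-attached} to an algebraic number
$\alpha\in(0,1)$ if it converges to $\alpha$ and $\Psi(\gamma_\mu,H(\alpha))<\eps$ for all
large $\mu$.
\end{definition}

\textbf{Notation.} For $2\le k\le n$ we write $n=j_kk+r_k$ with $0\le r_k<k$, and we drop
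the index when $k$ is clear. The integer $k$ divides neither $n+1$ nor $n+2$ exactly when
$r_k\le k-3$.

\subsection{Two upper bounds for $\psi$}

\begin{lemma}\label{lem:power}
Let $P\in\Z[X]$ have degree $k$, where $2\le k\le n$. For $\gamma\in(0,1)$ and
$T\ge CH(P)^j$, we have
\[
\psi(\gamma,T)\le C\bigl(T^k|P(\gamma)|H(P)^r\bigr)^j.
\]
\end{lemma}

\begin{proof}
By the box principle there is a nonzero $G\in\Z[X]_r$ with $H(P^jG)\le T$ and
$|G(\gamma)|\ll(H(P)^j/T)^r$. The polynomial $P^jG$ gives the bound.
\end{proof}

\begin{lemma}\label{lem:dual}
Let $\gamma\in(0,1)$, $|x|\ge2$ and $0<\theta\le1$. Let $\lambda$ be a linear form on
$\R[X]_n$ which takes integer values on $\Z[X]_n$ and satisfies
\[
|\lambda(F)-xF(\gamma)|\le\theta H(F)\quad\text{for all }F.
\]
Then $\psi(\gamma,T)\le C\theta T$ whenever $T^n\ge C|x|$.
\end{lemma}

\begin{proof}
The form $\lambda$ is nonzero and has norm $\ll|x|$. So the integer points of its kernel
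form a lattice of rank $n$ and covolume $\ll|x|$. On the kernel we have
$|F(\gamma)|\le\theta H(F)/|x|$. Hence the conditions $H(F)\le T$ and
$|F(\gamma)|\le C\theta T^{1-n}$ define a symmetric convex subset of the kernel of volume
\[
\gg T^{n-1}\min\{T,C|x|T^{1-n}\}=C|x|.
\]
Minkowski's Theorem applies when $C$ is large enough.
\end{proof}

\subsection{An integral linear form}

\begin{lemma}\label{lem:integral}
Let $S\in\Z[X]$ be primitive and irreducible of degree $k$, with roots
$\gamma=\gamma_1,\ldots,\gamma_k$. Put $M_e=\{F(\gamma):F\in\Z[X]_e\}$. Let $P\in\Z[X]$ and
$\rho\in\Z$ satisfy $P(\gamma)\ne0$ and $\rho M_{2k}\subset P(\gamma)M_k$. Then
\[
\lambda(F)=\rho^j\sum_{i=1}^k\frac{F(\gamma_i)}{S'(\gamma_i)P(\gamma_i)^j}
\]
is an integer for all $j\ge1$ and all $F\in\Z[X]_{(j+1)k-2}$.
\end{lemma}

\begin{proof}
For $e\ge k$, the group $M_{e+k}$ is generated by the $\gamma^hM_{2k}$ with
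$0\le h\le e-k$. So multiplication by $\rho/P(\gamma)$ maps $M_{e+k}$ into $M_e$. Set
$z=\rho^jF(\gamma)/P(\gamma)^j$. It follows that $\gamma^hz=F_h(\gamma)$ with
$F_h\in\Z[X]_k$, for $h=0,1,2$.

By Gauss's Lemma, $S$ divides $XF_0-F_1$ and $XF_1-F_2$ in $\Z[X]$. The coefficients of
$X^k$ in $F_0$ and $F_1$ are therefore multiples of the leading coefficient $s$ of $S$.
Subtracting integer multiples of $S$, we may suppose that $F_0$ and $F_1$ have degree less
than $k$. Then $XF_0-F_1=mS$ with $m\in\Z$, so the coefficient of $X^{k-1}$ in $F_0$ is
$ms$. Lagrange's formula gives $\lambda(F)=\sum_iF_0(\gamma_i)/S'(\gamma_i)=m$.
\end{proof}

\section{Units and approximation to algebraic numbers}

In this section $P\in\Z[X]$ is irreducible of degree $k$, with $2\le k\le n$. Its roots
$\alpha=\alpha_1,\ldots,\alpha_k$ are real, and $\alpha\in(0,1)$. We put
$N(F)=F(\alpha_1)\cdots F(\alpha_k)$.

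For $\eta>0$ and $F\in\Z[X]_m$ with $F(\alpha)\ne0$, we have
\begin{equation}\label{eq:LS}
|F(\alpha)|\gg H(F)^{1-k}\quad\text{and}\quad|F(\alpha)|\gg H(F)^{-m-\eta},
\end{equation}
with constants depending on $\alpha$, $m$ and $\eta$. The first bound is Liouville's
inequality. The second is Schmidt's Theorem \cite[Chapter VI]{Sch}.

\subsection{Multiplication by units}

\begin{lemma}\label{lem:units}
Let $l\ge k-1$, and let $A\in\Z[X]_l$ with $A(\alpha)\ne0$. Let $c_2,\ldots,c_k$ be
positive real numbers. Assume either that they are all equal or that Conjecture L holds.
Then there are real numbers $U_\mu\to\infty$ and polynomials $R_\mu\in\Z[X]_l$ such that
\[
N(R_\mu)=N(A),\qquad R_\mu(\alpha_i)/U_\mu\longrightarrow c_iA(\alpha_i)\quad(2\le i\le k).
\]
\end{lemma}

\begin{proof}
Let $\sigma_i$ be the embedding of $K=\Q(\alpha)$ which maps $\alpha$ to $\alpha_i$. The
group $\{F(\alpha):F\in\Z[X]_l\}$ is a full lattice in $K$, so the totally positive units
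which preserve it have finite index in the unit group. Their images under
\[
L(u)=(\log\sigma_2u,\ldots,\log\sigma_ku)
\]
form a lattice $\Lambda$ in $\R^{k-1}$. Write $\mathbf 1=(1,\ldots,1)$. It is enough to
find such units $u_\mu$, and real numbers $t_\mu\to+\infty$, with
$L(u_\mu)-t_\mu\mathbf 1\to(\log c_i)_i$. Indeed, we then take $U_\mu=e^{t_\mu}$ and
choose $R_\mu$ with $R_\mu(\alpha)=u_\mu A(\alpha)$.

If the $c_i$ are equal, this follows from the recurrence of linear flows on
$\R^{k-1}/\Lambda$. In general it follows from the density of $\R\mathbf 1$ in this torus,
which we now deduce from Conjecture L.

Suppose that the line is not dense. By Kronecker's Theorem there are independent totally
positive units $v_1,\ldots,v_{k-2}$ such that
\[
\det\bigl(\mathbf 1,L(v_1),\ldots,L(v_{k-2})\bigr)=0.
\]
Let $w_1,\ldots,w_m$ be a basis of the multiplicative group generated by all the
$\sigma_iv_h$. The determinant is an integer polynomial in $\log w_1,\ldots,\log w_m$, and
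by Conjecture L this polynomial is zero. The determinant therefore still vanishes if every
$\sigma_i$ is replaced by $\tau\sigma_i$, where $\tau$ is any automorphism of the Galois
closure of $K$.

Let $W\subset\R^k$ be the span of the $k-2$ vectors $(\log\sigma_iv_h)_{1\le i\le k}$.
These vectors have coordinate sum zero, so they stay independent when any one coordinate is
deleted. Taking $\tau\sigma_1=\sigma_i$, we see that $W$ contains the vector whose $i$-th
coordinate is $1-k$ and whose other coordinates are $1$. This holds for every $i$, hence
$\dim W\ge k-1$, a contradiction.
\end{proof}

\begin{remark}\label{rem:reduce}
Let $l\ge k-1$, $S_\mu\in\Z[X]_l$, $B\in\R[X]_l$ and $U_\mu\to\infty$. Suppose that
$S_\mu(\alpha_i)/U_\mu\to B(\alpha_i)$ for $1\le i\le k$. Then the remainder of
$S_\mu-U_\mu B$ modulo $P$ has height $o(U_\mu)$. Round the coefficients of the quotient to
integers, and subtract the corresponding multiple of $P$ from $S_\mu$. We obtain
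$S_\mu/U_\mu\to B$ without changing the values $S_\mu(\alpha_i)$. In Lemma \ref{lem:units}
we have $R_\mu(\alpha)\to0$, so this applies to any $B\in\R[X]_l$ with $B(\alpha)=0$ and
$B(\alpha_i)=c_iA(\alpha_i)$ for $i\ge2$.
\end{remark}

\subsection{The roots of the new polynomials}

\begin{definition}
A real polynomial $B$ is \emph{adapted} to $(P,\alpha)$ if its roots are real and simple,
and $\alpha$ is the one and only common root of $B$ and $P$. We use the same term when $P$
has real coefficients. For such a $B$ and a real number $N$, we set
\[
\kappa(P,N,B)=\frac{|N|\,H(P)^{r+1}H(B)^k}{|B'(\alpha)B(\alpha_2)\cdots B(\alpha_k)|}.
\]
\end{definition}

\begin{lemma}\label{lem:roots}
Let $B$ be adapted to $(P,\alpha)$ and of degree $l$, where $k-1\le l\le n$. Let
$S_\mu\in\Z[X]_l$ and $U_\mu\to\infty$ be such that $S_\mu/U_\mu\to B$ and $N(S_\mu)$ is a
nonzero constant $N$. For large $\mu$, let $\gamma_\mu$ be the root of $S_\mu$ which tends
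to $\alpha$.
\begin{enumerate}
\item[(i)] We have $|\gamma_\mu-\alpha|\asymp U_\mu^{-k}$.
\item[(ii)] If $C\kappa(P,N,B)^j<\eps$, then $(\gamma_\mu)$ is $\eps$-attached to $\alpha$.
\item[(iii)] If $l=k-1$, then $S_\mu$ is irreducible for all large $\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
From $N(S_\mu)=N$ and the mean value theorem we get
\begin{equation}\label{eq:gamma}
\gamma_\mu-\alpha\sim-\frac{S_\mu(\alpha)}{U_\mu B'(\alpha)}
\sim-\frac{N\,U_\mu^{-k}}{B'(\alpha)B(\alpha_2)\cdots B(\alpha_k)}.
\end{equation}
This proves (i), and shows that $H(S_\mu)^k|P(\gamma_\mu)|H(P)^r\ll_n\kappa(P,N,B)$ for
large $\mu$. For (ii), Lemma \ref{lem:power} then covers the range
$CH(P)^j\le T\le H(S_\mu)$. For larger $T$ we have $\psi(\gamma_\mu,T)=0$. For
$H(\alpha)\le T\le CH(P)^j$ we use \eqref{eq:lip} and $\psi(\alpha,T)=0$.

If $l=k-1$ and $S_\mu$ is reducible, its factors have degree at most $k-2$. By
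\eqref{eq:LS} we get $|S_\mu(\alpha)|\gg U_\mu^{2-k-1/2}$. This contradicts
$|S_\mu(\alpha)|\asymp U_\mu^{1-k}$ when $\mu$ is large.
\end{proof}

\begin{lemma}\label{lem:irred}
Let $c>0$ and $N\ne0$. There is a finite set $\mathcal F$ of complex numbers, containing no
root of $P$, with the following property. If $S\in\Z[X]_n$ is reducible and
\[
N(S)=N,\qquad|S'(\alpha)|\ge cH(S),\qquad|S(\alpha_i)|\ge cH(S)\quad(2\le i\le k),
\]
then $S$ has a root in $\mathcal F$.
\end{lemma}

\begin{proof}
Write $S=S_1S_2$ with nonconstant integer factors of heights $H_1$ and $H_2$. Since
\[
H_1H_2\ll|S'(\alpha)|\ll H_1|S_2(\alpha)|+H_2|S_1(\alpha)|,
\]
we may suppose that $|S_2(\alpha)|\gg H_2$. By Liouville's inequality,
\[
H_1^{1-k}H_2\ll|S(\alpha)|\ll(H_1H_2)^{1-k}.
\]
So $H_2\ll1$, and $S_2$ belongs to a finite set of polynomials coprime to $P$.
\end{proof}

\section{Lower bounds for the packing dimension: tools}

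\subsection{Regular sequences}

\begin{definition}
A \emph{regular sequence} of degree $k$ is a sequence of pairs $(P_\nu,\alpha_\nu)$ such
that
\begin{enumerate}
\item $P_\nu\in\Z[X]$ is irreducible of degree $k$, and $H(P_\nu)\to\infty$;
\item $P_\nu/H(P_\nu)$ tends to a polynomial $P_\infty$ with $k$ distinct real roots;
\item $\alpha_\nu$ is a root of $P_\nu$ and tends to a limit $\alpha_\infty\in(0,1)$.
\end{enumerate}
A \emph{companion} of the sequence is a polynomial $A\in\Z[X]$ such that the resultants
$\Res(P_\nu,A)$ are nonzero and bounded. It is called \emph{adapted} if it is adapted to
$(P_\infty,\alpha_\infty)$.
\end{definition}

For large $\nu$ the roots of $P_\nu$ are real, so Section 3 applies to
$(P_\nu,\alpha_\nu)$. We write $N_\nu$ for the corresponding function $N$. Conversely, if
the polynomials $S_\mu$ of Lemma \ref{lem:roots} are irreducible, then $(S_\mu,\gamma_\mu)$
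is a regular sequence with adapted companion $P$.

Let $A$ be a companion, so that $|N_\nu(A)|\ll H(P_\nu)^{-\deg A}$. Let $B_\nu$ be real
polynomials of degree $l$ with $B_\nu(\alpha_\nu)=0$. Suppose that they tend to a
polynomial of degree $l$ adapted to $(P_\infty,\alpha_\infty)$. Then $B_\nu$ is adapted to
$(P_\nu,\alpha_\nu)$ for large $\nu$, and
\begin{equation}\label{eq:key}
\kappa(P_\nu,N_\nu(A),B_\nu)\ll H(P_\nu)^{r_k+1-\deg A}.
\end{equation}
The right-hand side tends to zero as soon as $\deg A\ge r_k+2$.

We build the $B_\nu$ in two ways. First, if $A$ is an adapted companion, put
\begin{equation}\label{eq:tilde}
\widetilde A_\nu=A-A(\alpha_\nu)\frac{P_\nu}{P_\nu'(\alpha_\nu)(X-\alpha_\nu)}.
\end{equation}
This polynomial vanishes at $\alpha_\nu$ and agrees with $A$ at the other roots of $P_\nu$.
It tends to $A$, because $A(\alpha_\infty)=0$.

Second, let $k\ge3$ and $l\in\{k-1,k\}$. Choose a sign at each of the $k-1$ roots of
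$P_\infty$ other than $\alpha_\infty$. Fix a polynomial $G$ of degree $l-1$, coprime to
$P_\infty$ and with distinct rational roots, such that $(X-\alpha_\infty)G$ has the chosen
signs. This is possible because $G$ needs at most $k-2$ sign changes. We call
$(X-\alpha_\nu)G$ the \emph{model of degree $l$} with these signs. For large $\nu$ it has
the same signs at the corresponding roots of $P_\nu$. There are finitely many choices of
signs, so estimates involving models are uniform in this choice.

\subsection{Lowering the degree}

\begin{lemma}\label{lem:down}
Let $3\le k\le n$ with $r_k\le k-3$, and let $\eps>0$. Let $(P_\nu,\alpha_\nu)$ be a
regular sequence of degree $k$ with a companion $A$ of degree $k-1$. Assume either that $A$
is adapted or that Conjecture L holds. Then, for every large $\nu$, there is a regular
sequence of degree $k-1$ which is $\eps$-attached to $\alpha_\nu$ and has an adapted
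companion of degree $k$. Under Conjecture L, we may also require its limit polynomial to
have a rational root.
\end{lemma}

\begin{proof}
If $A$ is adapted, take $B_\nu=\widetilde A_\nu$. Under Conjecture L, take instead the
model of degree $k-1$ which has the signs of $A$ at the roots of $P_\nu$ other than
$\alpha_\nu$. By \eqref{eq:key}, $\kappa(P_\nu,N_\nu(A),B_\nu)$ tends to zero.

Fix a large $\nu$. Lemma \ref{lem:units} and Remark \ref{rem:reduce} give
$S_\mu\in\Z[X]_{k-1}$ with $N_\nu(S_\mu)=N_\nu(A)$ and $S_\mu/U_\mu\to B_\nu$. We conclude
by Lemma \ref{lem:roots} (ii) and (iii). The new companion is $P_\nu$.
\end{proof}

\subsection{Keeping the degree}

After Lemma \ref{lem:down}, the companion has too large a degree for a second descent. The
next lemma replaces it. It is needed only for Theorem \ref{thm:two}.

\begin{lemma}\label{lem:level}
Assume Conjecture L. Let $3\le k\le n$ with $r_k\le k-2$, and let $\eps>0$. Let
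$(P_\nu,\alpha_\nu)$ be a regular sequence of degree $k$ with a companion $A$ of degree
$k+1$. Suppose that $P_\infty$ has a rational root. Then, for every large $\nu$, there is a
regular sequence of degree $k$ which is $\eps$-attached to $\alpha_\nu$ and has a companion
of degree $k-1$.
\end{lemma}

\begin{proof}
Write the rational root as $y=y_0/y_1$ in lowest terms. Put $Y=y_1X-y_0$, and choose
$Z\in\Z[X]_1$ with $y_1Z(y)=1$. The nonzero integers
\[
q_\nu=y_1^kP_\nu(y),\qquad\rho_\nu=q_\nu\Res(P_\nu,A)
\]
satisfy $\rho_\nu=o(H(P_\nu))$. We fix a large $\nu$ and drop this index.

\textbf{Step 1: the polynomials.} Let $B=(X-\alpha)G$ be the model of degree $k$ which has
the sign of $qA(\alpha_i)/Y(\alpha_i)$ at $\alpha_i$, for $2\le i\le k$. Lemma
\ref{lem:units} gives $R_\mu\in\Z[X]_{k+1}$ with $N(R_\mu)=N(A)$ and
\[
R_\mu(\alpha_i)/U_\mu\longrightarrow B(\alpha_i)Y(\alpha_i)/q\qquad(1\le i\le k).
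\]
The integer polynomial $qR_\mu-y_1^{k+1}R_\mu(y)ZP$ vanishes at $y$. By Gauss's Lemma,
\begin{equation}\label{eq:euclid}
qR_\mu=YS_\mu+E_\mu P,\qquad S_\mu\in\Z[X]_k,\quad E_\mu\in\Z[X]_1.
\end{equation}
A relation of this form persists when an integer multiple of $P$ is added to $S_\mu$. The
number $N(S_\mu)=q^kN(A)/N(Y)$ is constant, and by Remark \ref{rem:reduce} we may suppose
that $S_\mu/U_\mu\to B$.

Let $y'$ be a root of $G$. It is rational and $S_\mu(y')=o(U_\mu)$. Adding $m_\mu P$ with
an integer $m_\mu=o(U_\mu)$, we may suppose that $|S_\mu(y')|\le|P(y')|$. Now take the set
$\mathcal F$ of Lemma \ref{lem:irred}, with $c$ small in terms of $B$ and $P$. Each element
of $\mathcal F$ is a root of $S_\mu+mP$ for at most one $m$. So for large $\mu$ one of the
polynomials $S_\mu+mP$ with $0\le m\le\card\mathcal F$ is irreducible, and we rename it
$S_\mu$.

We have obtained a regular sequence $(S_\mu,\gamma_\mu)$ of degree $k$ with
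$\gamma_\mu\to\alpha$, for which $S_\mu(y')$ is nonzero and bounded. The $(k-1)$-th power
of the minimal polynomial of $y'$ is a companion of it.

\textbf{Step 2: a linear form.} We now drop the index $\mu$ too. The Sylvester map
\[
\Z[X]_k\times\Z[X]_{k-1}\to\Z[X]_{2k},\qquad(A_1,A_2)\mapsto A_1P+A_2R,
\]
has determinant $\pm\Res(P,A)$, because $N(R)=N(A)$. So for each $F\in\Z[X]_{2k}$ we can
write $\Res(P,A)F=A_1P+A_2R$. By \eqref{eq:euclid},
\[
\rho F(\gamma)=(qA_1+EA_2)(\gamma)\,P(\gamma),\qquad qA_1+EA_2\in\Z[X]_k.
\]
Thus Lemma \ref{lem:integral} applies to the primitive part $S_*$ of $S$, with $j=j_k$.
Since $n\le(j+1)k-2$, the form $\lambda$ takes integer values on $\Z[X]_n$.

The content of $S$ divides the constant $\Res(P,S)$, so $H(S_*)\asymp_\nu U$. By Lemma
\ref{lem:roots} (i), the term of $\lambda(F)$ which comes from $\gamma$ is $xF(\gamma)$
with
\[
|x|=\frac{|\rho|^j}{|S_*'(\gamma)||P(\gamma)|^j}\asymp_\nu U^{jk-1}.
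\]
The other roots of $S$ tend to the roots of $G$. At these points we have $|P|\gg H(P)$ and
$|S_*'|\gg H(S_*)$ for large $\mu$, with constants independent of $\nu$. Hence Lemma
\ref{lem:dual} applies with
\[
\theta=\frac{C'}{H(S_*)}\Bigl(\frac{|\rho|}{H(P)}\Bigr)^j,
\]
where $C'$ does not depend on $\nu$.

\textbf{Step 3: the bound for $\psi$.} We may suppose that $\nu$ was chosen with
$CC'(|\rho|/H(P))^j\le\eps/2$. By \eqref{eq:lip}, Lemma \ref{lem:power} and Lemma
\ref{lem:roots} (i), there is $c_\nu>0$ such that $\psi(\gamma,T)\le\eps/2$ for
$H(\alpha)\le T\le c_\nu U$ and all large $\mu$. If $c_\nu U\le T\le H(S_*)$, then
$T^n\ge C|x|$ for large $\mu$, because $jk-1<n$. Lemma \ref{lem:dual} then gives
$\psi(\gamma,T)\le C\theta T\le\eps/2$. For larger $T$ we have $\psi(\gamma,T)=0$.
\end{proof}

\subsection{Raising the degree}

\begin{lemma}\label{lem:up}
Let $2\le a<b\le n$, let $\iota\in\{0,1\}$, and put $g=b-a-\iota$. Let $\eps>0$, and let
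$(P_\nu,\alpha_\nu)$ be a regular sequence of degree $a$ with an adapted companion $A$ of
degree $a+1$. For every large $\nu$ there are real numbers $U_\mu\to\infty$ and finite sets
$\Gamma_\mu$ of pairs $(S,\gamma)$ with the following properties.
\begin{enumerate}
\item[(i)] We have $\card\Gamma_\mu\gg U_\mu^{g+1}$. For each $\eta>0$, the numbers
$\gamma$ from distinct pairs are at distance $\gg U_\mu^{-(a+g+1)-\eta}$. The implied
constants do not depend on $\mu$.
\item[(ii)] Choose one pair in each of infinitely many sets $\Gamma_\mu$. Then some
subsequence of these pairs is regular of degree $b$, is $\eps$-attached to $\alpha_\nu$,
and has $P_\nu$ as an adapted companion. If $\iota=1$, it also has a companion of degree
$b-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a real polynomial $G$ of degree $b-a$ such that $GP_\infty$ has distinct real roots.
For a small $\delta>0$, the polynomial $GP_\infty+\delta A$ has degree $b$ and is adapted
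to $(P_\infty,\alpha_\infty)$. It is the limit of
\[
B_\nu=(G+t_\nu)P_\nu/H(P_\nu)+\delta\widetilde A_\nu,
\]
where we choose real numbers $t_\nu\to0$ so that $B_\nu$ has a rational root. Such a choice
exists because, for $t_\nu=0$, the polynomial $B_\nu$ has a real root which is not a root
of $P_\nu$. Since $a+1\ge r_a+2$, the estimate \eqref{eq:key} shows that
$C\kappa(P_\nu,N_\nu(A),B_\nu)^{j_a}<\eps$ for large $\nu$. We fix such a $\nu$ and drop
this index.

Lemma \ref{lem:units}, with all $c_i$ equal to $\delta$, and Remark \ref{rem:reduce} give
$R_\mu\in\Z[X]_b$ with $N(R_\mu)=N(A)$ and $R_\mu/U_\mu\to B$. If $\iota=0$, put $Y=1$. If
$\iota=1$, let $Y\in\Z[X]$ be the minimal polynomial of a rational root $y$ of $B$. In that
case we add to $R_\mu$ a multiple $m_\mu P$, with an integer $m_\mu=o(U_\mu)$, so that
$0<|R_\mu(y)|\le|P(y)|$. For a small $\tau>0$, consider the polynomials
\[
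S=R_\mu+YMP,\qquad M\in\Z[X]_g,\quad H(M)\le\tau U_\mu.
\]
They satisfy $N(S)=N(A)$. As $\mu\to\infty$, the limit points of $S/U_\mu$ lie in the
compact set
\[
\mathcal K=\{B+YMP:M\in\R[X]_g,\ H(M)\le\tau\}.
\]
If $\tau$ is small, all the elements of $\mathcal K$ have degree $b$, are adapted to
$(P,\alpha)$, and satisfy the inequality in Lemma \ref{lem:roots} (ii).

Let $\Gamma_\mu$ consist of the irreducible polynomials $S$, each paired with its root
$\gamma$ nearest to $\alpha$. Assertion (ii) follows from compactness and Lemma
\ref{lem:roots}. When $\iota=1$ we have $S(y)=R_\mu(y)$, so $Y^{b-1}$ is a companion.

By Lemma \ref{lem:irred}, for large $\mu$ a reducible $S$ has a root $z$ in a fixed finite
set, and $Y(z)P(z)\ne0$. The equation $S(z)=0$ determines the constant coefficient of $M$
from the others. So only $O(U_\mu^g)$ polynomials are reducible, and
$\card\Gamma_\mu\gg U_\mu^{g+1}$.

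It remains to separate the roots. Write $U=U_\mu$. By \eqref{eq:gamma} and compactness we
have $|\gamma-\alpha|\asymp U^{-a}$ on $\Gamma_\mu$, with constants which stay valid when
$\tau$ decreases. Let $(S,\gamma)$ and $(S^*,\gamma^*)$ come from $M\ne M^*$, and put
$D=M^*-M$. Then
\begin{equation}\label{eq:sep}
U|\gamma-\gamma^*|\gg|S^*(\gamma)|=|Y(\gamma)D(\gamma)P(\gamma)|\gg U^{-a}|D(\gamma)|.
\end{equation}
Write $D=P_*^hD_1$, where $P_*$ is the primitive part of $P$, $D_1\in\Z[X]_{g-ha}$ and
$D_1(\alpha)\ne0$. We have $H(D_1)\ll\tau U$, hence
$|D_1(\gamma)-D_1(\alpha)|\ll\tau U^{1-a}$. On the other hand, $|D_1(\alpha)|\gg U^{1-a}$
by Liouville's inequality. For $\tau$ small enough, Schmidt's Theorem therefore gives
\[
|D_1(\gamma)|\ge\tfrac12|D_1(\alpha)|\gg U^{-(g-ha)-\eta}.
\]
So $|D(\gamma)|\gg U^{-g-\eta}$, and \eqref{eq:sep} completes the proof of (i).
\end{proof}

\section{Lower bounds for the packing dimension: proofs}

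We treat the two theorems together. For Theorem \ref{thm:one} we take $a=k-1$, $b=k$ and
$\iota=0$. For Theorem \ref{thm:two} we take $\iota=1$. With $g=b-a-\iota$, the bound to be
proved is in both cases
\[
s=\frac{g+1}{a+g+1}.
\]

A \emph{base sequence} is a regular sequence of degree $a$ with an adapted companion of
degree $a+1$. Base sequences exist. Indeed, let $P$ be irreducible of degree $a+1$ with
real roots, one of which is $\alpha\in(0,1)$. Let $G\in\Z[X]$ have degree $a-1$ and
distinct rational roots, and put $A=(qX-p)G$. If the rational $p/q$ is close enough to
$\alpha$, the polynomial $\widetilde A$ defined as in \eqref{eq:tilde} has degree $a$ and
is adapted to $(P,\alpha)$. Lemma \ref{lem:units}, Remark \ref{rem:reduce} and Lemma
\ref{lem:roots} (iii) then give a base sequence with companion $P$.

The terms $\alpha_\nu$ of a base sequence differ from their limit, which is a root of the
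companion. Hence $H(\alpha_\nu)\to\infty$.

\begin{proposition}\label{prop:step}
Let $0<s'<s$ and $\eps>0$. Every term $\alpha$ of large enough index in a given base
sequence has the following property.

$(*)_\eps$ For each neighbourhood $V$ of $\alpha$, there are arbitrarily small $\delta>0$
for which one can find at least $\delta^{-s'}$ open intervals in $V$, at mutual distances
at least $\delta$, each containing a base sequence whose terms $\beta$ satisfy
$\Psi(\beta,H(\alpha))<\eps$.
\end{proposition}

\begin{proof}
Say that an algebraic number $\gamma$ \emph{descends} if every neighbourhood of $\gamma$
contains a base sequence whose terms $\beta$ satisfy $\Psi(\beta,H(\gamma))<\eps$. By Lemma
\ref{lem:trans}, if a sequence of numbers which descend is $\eps$-attached to $\gamma$,
then $\gamma$ descends.

Let $a<m\le b$. Consider a regular sequence of degree $m$ with a companion of degree $m-1$,
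which we suppose adapted in the case of Theorem \ref{thm:one}. We claim that its terms of
large index descend. For $m=a+1$ this is Lemma \ref{lem:down}, and Theorem \ref{thm:one}
needs nothing more. For $m>a+1$ we argue by induction, under Conjecture L. To each term of
large index, Lemma \ref{lem:down} attaches a regular sequence of degree $m-1$ which
satisfies the hypotheses of Lemma \ref{lem:level}. To each term of large index of this
second sequence, Lemma \ref{lem:level} attaches a regular sequence of degree $m-1$ with a
companion of degree $m-2$. The induction hypothesis applies to this third sequence, and the
claim follows.

Now take the sets $\Gamma_\mu$ which Lemma \ref{lem:up} provides for $\alpha$. For large
$\mu$, every $\gamma$ occurring in $\Gamma_\mu$ lies in the interior of $V$, satisfies
$\Psi(\gamma,H(\alpha))<\eps$, and descends. Otherwise we could choose an exception for
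infinitely many $\mu$, against Lemma \ref{lem:up} (ii) and the claim for $m=b$.

Choose $\eta>0$ with $s'(a+g+1+2\eta)<g+1$, and put $\delta=U_\mu^{-(a+g+1)-2\eta}$. By
Lemma \ref{lem:up} (i), for large $\mu$ there are at least $\delta^{-s'}$ numbers $\gamma$,
at mutual distances at least $2\delta$. By Lemma \ref{lem:trans}, small intervals around
them have the required property.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:one} and \ref{thm:two}]
Fix $0<s'<s$. We construct finite sets $J_1,J_2,\ldots$ of algebraic numbers such that each
$\alpha\in J_i$ has the property $(*)_{1/i}$. To each of them we assign a closed interval
$I(\alpha)\subset(0,1)$ centred at $\alpha$, of length at most $1/i$. The set $J_1$
consists of one term of large index in a base sequence.

Let $\alpha\in J_i$. Apply $(*)_{1/i}$ with $V=I(\alpha)$ and some $\delta(\alpha)<1/i$. In
each of the resulting intervals, pick a term $\beta$ of the base sequence which has the
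property $(*)_{1/(i+1)}$ and satisfies $H(\beta)>H(\alpha)$. Proposition \ref{prop:step}
makes this possible. These numbers $\beta$ are the children of $\alpha$, and $J_{i+1}$ is
the set of all the children. By \eqref{eq:lip}, we can choose $I(\beta)$ inside the same
open interval and so short that
\begin{equation}\label{eq:final}
\psi(\xi,T)<1/i\qquad\text{for }\xi\in I(\beta)\text{ and }H(\alpha)\le T\le H(\beta).
\end{equation}

Let $E=\bigcap_i\bigcup_{\alpha\in J_i}I(\alpha)$. This set is compact and meets every
$I(\alpha)$. By \eqref{eq:final}, $\psi(\xi,T)\to0$ for all $\xi\in E$.

An open set $V$ which meets $E$ contains an interval $I(\alpha)$ with $\alpha\in J_i$, for
every large $i$. So $E\cap V$ contains at least $\delta(\alpha)^{-s'}$ points at mutual
distances at least $\delta(\alpha)$, and its upper box dimension is at least $s'$. By
Baire's Theorem, any countable cover of $E$ by closed sets has a member which contains such
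a set $E\cap V$. Packing dimension is modified upper box dimension \cite[Chapter 3]{Fa},
hence $\dim_PE\ge s'$. Removing the countably many algebraic numbers does not change this
bound. Thus $\dim_P\cS_n\ge s'$, and we let $s'$ tend to $s$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:one} and \ref{cor:two}]
Theorem \ref{thm:one} applies with $k=n$, and with $k=3$ when $3$ divides $n$. By
Chebyshev's estimates, some prime $k\ll\log n$ does not divide $(n+1)(n+2)$. This prime is
odd, and it is at most $n$ when $n$ is large. Corollary \ref{cor:one} follows.

Theorem \ref{thm:two} applies with $a=\lfloor n/2\rfloor+1$ and $b=n$, which gives the
first bound of Corollary \ref{cor:two}. Erd\H os \cite{Er} proved that the density of the
integers with a divisor in $(y,2y]$ tends to $0$ as $y\to\infty$. Fix $m$ with
$2^{-m}<\eps$. The density of the integers $n$ such that $n+1$ or $n+2$ has a divisor in
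$(a,2^ma]$ then tends to $0$ as $a\to\infty$. For all the other $n\ge2^ma$, Theorem
\ref{thm:two} gives $\dim_P\cS_n\ge1-2^{-m}>1-\eps$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCC} Y. Bugeaud, Y. Cheung and N. Chevallier, Hausdorff dimension and uniform
exponents in dimension two, Math. Proc. Cambridge Philos. Soc. 167 (2019), 249--284.

\bibitem{BL} Y. Bugeaud and M. Laurent, Exponents of Diophantine approximation and Sturmian
continued fractions, Ann. Inst. Fourier 55 (2005), 773--804.

\bibitem{BS} Y. Bugeaud and J. Schleischitz, On uniform approximation to real numbers, Acta
Arith. 175 (2016), 255--268.

\bibitem{Cas} J. W. S. Cassels, An introduction to Diophantine approximation, Cambridge
University Press, 1957.

\bibitem{Ch} Y. Cheung, Hausdorff dimension of the set of singular pairs, Ann. of Math. 173
(2011), 127--167.

\bibitem{CC} Y. Cheung and N. Chevallier, Hausdorff dimension of singular vectors, Duke
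Math. J. 165 (2016), 2273--2329.

\bibitem{DFSU} T. Das, L. Fishman, D. Simmons and M. Urba\'nski, A variational principle in
the parametric geometry of numbers, Adv. Math. 437 (2024), 109435.

\bibitem{DS} H. Davenport and W. M. Schmidt, Approximation to real numbers by algebraic
integers, Acta Arith. 15 (1969), 393--416.

\bibitem{Er} P. Erd\H os, Note on sequences of integers no one of which is divisible by any
other, J. London Math. Soc. 10 (1935), 126--128.

\bibitem{Fa} K. Falconer, Fractal geometry, second edition, Wiley, 2003.

\bibitem{KMW} D. Kleinbock, N. Moshchevitin and B. Weiss, Singular vectors on manifolds and
fractals, Israel J. Math. 245 (2021), 589--613.

\bibitem{Mo} N. Moshchevitin, Approximation to a real number and its cube by rational
numbers, arXiv:2611.35899.

\bibitem{Pe} L. G. Peck, Simultaneous rational approximations to algebraic numbers, Bull.
Amer. Math. Soc. 67 (1961), 197--201.

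\bibitem{PR} G. Prasad and A. S. Rapinchuk, Weakly commensurable arithmetic groups and
isospectral locally symmetric spaces, Publ. Math. IH\'ES 109 (2009), 113--184.

\bibitem{Roy} D. Roy, Approximation to real numbers by cubic algebraic integers I, Proc.
London Math. Soc. 88 (2004), 42--62.

\bibitem{Sch} W. M. Schmidt, Diophantine approximation, Lecture Notes in Math. 785,
Springer, 1980.

\bibitem{Sh} N. A. Shah, Equidistribution of expanding translates of curves and Dirichlet's
theorem on Diophantine approximation, Invent. Math. 177 (2009), 509--532.

\bibitem{Wo} M. M. Wood, Rings and ideals parameterized by binary $n$-ic forms, J. London
Math. Soc. 83 (2011), 208--231.

\end{thebibliography}

\end{document}
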